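\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\FS}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\Gtwo}{\mathrm G_2}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\Spin}{\mathrm{Spin}}
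\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Hermitian Yang--Mills singularities of least density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.} We study the energy density at singular points of Hermitian
Yang--Mills connections, normalised so that one instanton bubble has density $1$. In every
dimension and for every compact simple structure group, we prove that the only non-flat
tangent cones of density less than $1$ are the Fubini--Study cones, whose densities are
$k/(2k-2)$ with $k\geq3$. This determines the optimal constant in the
$\varepsilon$-regularity theorem for each dimension and each group. It also gives a sharp
lower bound for the density in terms of the codimension of the singular set, and a sharp
Liouville theorem on $\C^m$. We then apply the result to limits of $\Gtwo$- and
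$\Spin(7)$-instantons.

\tableofcontents

\section{Introduction}

A connection $A$ on a principal $K$-bundle over a K\"ahler manifold $(X,\omega)$ of complex
dimension $m$ is \emph{Hermitian Yang--Mills} (HYM) if its curvature satisfies
\begin{align*}
F_A^{0,2}=0,\qquad \Lambda_\omega F_A=0 .
\end{align*}
For $m=2$ these are the anti-self-duality equations, and point singularities of finite
energy are removable. For $m\geq3$ there are genuine singularities. Their size is measured
by the \emph{density}
\begin{align*}
\Theta(A;x)=\lim_{r\to0}\ \frac{1}{8\pi^2\,\alpha_{2m-4}\,r^{2m-4}}\int_{B_r(x)}|F_A|^2 ,
\end{align*}
where $\alpha_d$ is the volume of the unit ball in $\R^d$. We normalise the norm so that the
basic instanton on $\R^4$ has energy $8\pi^2$. One such instanton bubbling off along a
submanifold of real codimension four then has density $1$.

The compactness theory of Yang--Mills connections rests on the $\varepsilon$-regularity
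theorem of Uhlenbeck and Nakajima \cite{Uhl,Nak}, extended to singular connections by
Tao--Tian \cite{TT}. It says that a point of sufficiently small density is regular. In
dimension four, the energy needed for an instanton to concentrate is fixed by topology. In
higher dimensions the density of a singular point need not be an integer, and the proofs of
$\varepsilon$-regularity do not identify the threshold. One would like to know the least
possible density of a singularity and the cones which attain it. The corresponding questions
for area-minimising hypersurfaces and for K\"ahler--Einstein metrics are discussed in
\cite{IW} and \cite{SS}.

Much is known about individual HYM singularities. Bando--Siu \cite{BS} showed that they are
singularities of reflexive sheaves, and Tian \cite{Tian} constructed their tangent cones.
Jacob--S\'a Earp--Walpuski \cite{JSW} in a special case, and Chen--Sun \cite{CS1,CS2} in
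general, proved that the tangent cone is unique and described it by stable sheaves on
$\PP^{m-1}$. For $m=3$ and a unitary structure group, the Riemann--Roch inequality for
stable bundles on the plane \cite{DLP} shows that the least density is $3/4$. It is attained
by the cone over the Fubini--Study connection on $T\PP^2$. The same cone is singled out by
its deformation theory in the work of Wang \cite{Wang} and Gutwein--Wang \cite{GW}. The
Riemann--Roch argument does not extend to $m\geq4$, because a stable sheaf may become
unstable on every plane. The bundle $T\PP^{m-1}$ itself does, and its cone has density less
than $3/4$. As far as we know, the least density had not been determined for any $m\geq4$.

In this article we solve the problem for HYM connections in all dimensions and for all
compact simple groups. The model singularities are the \emph{Fubini--Study cones} $\FS_k$,
for $3\leq k\leq m$. The cone $\FS_k$ is the pullback to $\C^k\times\C^{m-k}$ of the
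canonical $\SU(k-1)$-connection on the Sasaki--Einstein sphere $S^{2k-1}$. Its density is
\begin{align*}
\Theta_k=\frac{k}{2(k-1)}\in\Big\{\frac34,\ \frac23,\ \frac58,\ \dots\Big\}.
\end{align*}
We show that there are no other non-flat cones of density less than $1$.

\medskip

In \S\ref{prelims} we fix the normalisations, state the analytic results that we use, and
describe the cones $\FS_k$.

In \S\ref{projective} we bound the discriminant of a principal bundle on projective space
with stable adjoint sheaf in terms of its splitting type on a general line (Theorem
\ref{bound}). The use of the splitting type to estimate $c_2$ goes back to
Elencwajg--Forster \cite{EF}; see also \cite{BR}. The use of a pencil together with stability
is due to Langer \cite{Lan}. For sheaves on the plane, the inequality
$\Delta\geq\frac12|\mu|^2$ which underlies Theorem \ref{bound} is a case of his restriction
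inequality. We work with all the lines through one point, so that no restriction theorem is
needed, and we combine strict stability with a congruence in the coroot lattice. This
excludes every group except $\mathrm{PGL}_r$, and for that group we identify the sheaf
(Proposition \ref{typeA}).

In \S\ref{small} we classify the cones of density less than $1$ (Theorem \ref{cones}). It
follows that if the singular set has complex codimension $l$ at $x$, then
\begin{align*}
\Theta(A;x)\geq\frac{l}{2(l-1)}
\end{align*}
(Theorem \ref{points}). In particular every singular point has density greater than $1/2$,
whatever the dimension and the group. We also obtain a sharp Liouville theorem (Theorem
\ref{liouville}) and the optimal $\varepsilon$-regularity constant (Theorem \ref{epsreg}),
whose values are recorded in Table \ref{tableeps}. Finally we prove that, for limits of
$\Gtwo$-instantons, singular points of density less than $3/4$ are isolated, with an
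analogous statement for $\Spin(7)$ (Theorem \ref{exceptional}). We do not determine the least
density of an isolated $\Gtwo$ or $\Spin(7)$ singularity, nor that of a general Yang--Mills
singularity.

\section{Preliminaries}\label{prelims}

\subsection{Hermitian Yang--Mills connections}

Throughout, $m\geq3$, $n=m-1$, and $K$ is a compact connected simple Lie group with Lie
algebra $\fk$ and dual Coxeter number $h^\vee$. All our statements concern the adjoint bundle,
so we take $K$ to be of adjoint type. For a general compact group they apply to each simple
factor. For $\mathrm U(r)$ they apply to the trace-free part of the curvature.

We use the inner product
\begin{align*}
(\xi,\xi')=-\frac1{2h^\vee}\tr(\ad\xi\,\ad\xi')
\end{align*}
on $\fk$, which is $-\tr(\xi\xi')$ on $\mathfrak{su}(r)$. We put
$|F|^2=\sum_{a<b}|F_{ab}|^2$ and
\begin{align*}
\gamma(A)=-\frac1{8\pi^2}(F_A\wedge F_A).
\end{align*}
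The form $\gamma(A)$ represents $c_2(\ad P\otimes\C)/2h^\vee$. Its integral over a closed
oriented $4$-manifold is an integer if the bundle lifts to the universal cover of $K$
\cite[\S8]{AHS}. Under a non-zero homomorphism of compact simple Lie algebras, the inner
product pulls back to a positive integer multiple of the inner product. This integer is the
\emph{Dynkin index} \cite{Dyn}. For a HYM connection,
\begin{align}\label{calib}
\frac1{8\pi^2}|F_A|^2\vol=\gamma(A)\wedge\frac{\omega^{m-2}}{(m-2)!}.
\end{align}

A HYM connection is \emph{admissible} if it is smooth outside a closed set of locally finite
Hausdorff measure in real codimension four and has locally finite energy. For unitary
connections we allow $i\Lambda_\omega F$ to be a constant multiple of the identity. Stability
always means slope stability.

\begin{thm}[{Bando--Siu \cite{BS}; see also \cite[\S2.1]{CS1}}]\label{bandosiu}
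The holomorphic vector bundle defined by an admissible unitary HYM connection extends to a
reflexive sheaf, and the connection extends smoothly wherever this sheaf is locally free. On
a compact K\"ahler manifold the sheaf is polystable, it is stable if the holonomy
representation is irreducible, and it determines the connection up to isomorphism.
\end{thm}

We apply this to $\ad P\otimes\C$. The \emph{singular set} $S$ of $A$ is the set where the
reflexive extension is not locally free. It is an analytic set of complex codimension at
least three.

\subsection{Tangent cones}

We write $\Theta(A;x,r)$ for the ratio whose limit defines $\Theta(A;x)$. On $\C^m$ it is
non-decreasing in $r$, and on a K\"ahler manifold it is so up to a factor which tends to $1$
with $r$ \cite{Pri,Tian}. Moreover $\Theta(A;x)=0$ if and only if $x\notin S$ \cite{TT}. For
a connection on all of $\C^m$ we put $\Theta(A;\infty)=\lim_{r\to\infty}\Theta(A;0,r)$.

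A \emph{HYM cone} is an admissible HYM connection on $\C^m$ with $\iota_{\partial_r}F_A=0$.
For a cone, $\Theta(A;0,r)$ is independent of $r$, and we denote it by $\Theta(A)$.

\begin{thm}[{Tian \cite{Tian}, Chen--Sun \cite[\S2]{CS2}}]\label{tangent}
Let $A_i$ be a sequence of blow-ups of an admissible HYM connection $A$ at a point $x$, or a
sequence of blow-downs of a smooth HYM connection $A$ on $\C^m$ with
$\Theta(A;\infty)<\infty$. Up to gauge, a subsequence converges to a HYM cone $A_\infty$,
smoothly outside a closed set of locally finite $\cH^{2m-4}$-measure. Moreover
\begin{align*}
\frac1{8\pi^2}|F_{A_i}|^2\vol\ \rightharpoonup\ \frac1{8\pi^2}|F_{A_\infty}|^2\vol
+\sum_a n_a\,\cH^{2m-4}|_{\Sigma_a},
\end{align*}
where the $\Sigma_a$ are complex cones of codimension two and the $n_a$ are positive
integers. The density $\Theta(A;x)$, respectively $\Theta(A;\infty)$, is equal to
$\Theta(A_\infty)+\sum_an_a\deg\Sigma_a$.
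\end{thm}

This is usually stated for unitary groups, and we apply it to the adjoint bundle. The Lie
bracket is parallel and passes to the limit. The number $n_a$ is the limiting difference of
the integrals of $\gamma(A_i)$ and $\gamma(A_\infty)$ over a small $4$-ball transverse to
$\Sigma_a$ \cite{SW}. It is therefore the integral of $\gamma$ for a $K$-bundle over $S^4$,
and so it is an integer in our normalisation too. In particular, \emph{there is no bubbling
when the density is less than $1$}.

\subsection{The Fubini--Study cones}

Let $3\leq k\leq m$. The Fubini--Study metric is Einstein, so the $\PU(k-1)$-connection
induced by the Levi-Civita connection of $\PP^{k-1}$ is HYM. Its pullback to
$\C^k\setminus\{0\}$ is again HYM and has a unique lift to $\SU(k-1)$. On the unit sphere,
this lift is the canonical connection of \cite{HN}. We denote by $\FS_k$ its pullback to
$\C^m$ under the projection $z\mapsto z'=(z_1,\dots,z_k)$.

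The norm of the curvature of $\FS_k$ is a positive multiple of $|z'|^{-2}$. Hence $\FS_k$ is
a HYM cone whose singular set is the subspace $\{z'=0\}$. The corresponding projective
bundle on $\PP^n$ is the projectivisation of the sheaf $\cT_k$ defined by
\begin{align}\label{Tk}
0\longrightarrow\cO(-1)\xrightarrow{\ (z_1,\dots,z_k)\ }\cO^{k}\longrightarrow\cT_k
\longrightarrow0 .
\end{align}
This sheaf is reflexive, since it has a locally free resolution of length one and is locally
free outside codimension $k\geq3$.

We identify Chern classes on $\PP^n$ with integers. For a sheaf $E$ of rank $r$ we use the
discriminant
\begin{align*}
\Delta(E)=c_2-\frac{r-1}{2r}c_1^2=\frac{c_1^2}{2r}-\ch_2 .
\end{align*}
The sheaf $\cT_k$ has rank $k-1$ and $c_1=c_2=1$, so $\Delta(\cT_k)=\Theta_k$.

\section{Stable bundles on projective space}\label{projective}

\subsection{Lines through a point}

Let $E$ be a reflexive sheaf on $\PP^n$, with $n\geq2$. It is locally free outside
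codimension three, and on a general line it splits as $\bigoplus_j\cO(j)^{r_j}$. Let $x$ be a
point at which $E$ is locally free and such that the general line through $x$ has this
splitting type. Such points form a dense open set.

Let $b\colon Y\to\PP^n$ be the blow-up of $x$. Let $q\colon Y\to\PP^{n-1}$ be the projection,
whose fibres are the lines through $x$. We define $\cF^{\geq j}\subset b^*E$ to be the
saturation of the image of the evaluation map
\begin{align*}
q^*q_*\big(b^*E(-j)\big)\otimes b^*\cO(j)\longrightarrow b^*E .
\end{align*}
By base change, $\cF^{\geq j}$ restricts on a general fibre to
$\bigoplus_{i\geq j}\cO(i)^{r_i}$. The $\cF^{\geq j}$ form a filtration by subbundles over a
Zariski open set $Y^\circ$ whose complement has codimension at least two. In particular
$Y^\circ$ contains the general fibre of $q$, and also a general line which does not pass
through $x$.

Let $E^{\geq j}\subset E$ be the saturated subsheaf which agrees with $\cF^{\geq j}$ away
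from $x$, and put
\begin{align*}
d_j=\deg E^{\geq j}-\deg E^{\geq j+1}.
\end{align*}

\begin{lemma}\label{pencil}
With this notation, $\ \ch_2(E)\leq\sum_j\big(jd_j-\tfrac12j^2r_j\big)$.
\end{lemma}

\begin{proof}
Let $\Pi$ be a general plane through $x$. Its strict transform $\hat\Pi$ is ruled by $q$. The
class $h$ of a line and the class $f$ of a fibre generate its Picard group, with
$h^2=hf=1$ and $f^2=0$. The sheaf $b^*E$ is locally free on $\hat\Pi$, and
$\hat\Pi\setminus Y^\circ$ is finite. Extend the filtration from $\hat\Pi\cap Y^\circ$ to a
filtration of $b^*E|_{\hat\Pi}$ by saturated subsheaves. Its quotients $Q_j$ are torsion free
of rank $r_j$, and $c_1(Q_j)\cdot h=d_j$.

Suppose $r_j>0$ and put $N=Q_j(-jh)$. This sheaf is trivial on the general fibre, so
$c_1(N)=(d_j-jr_j)f$. The sheaf $N(-h)$ has no cohomology on the general fibre. Hence
$q_*N(-h)$, which is torsion free, vanishes, and $R^1q_*N(-h)$ has finite support. It
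follows that $\chi(N(-h))\leq0$.

The bundle $N'=\cO^{r_j-1}\oplus\cO((d_j-jr_j)f)$ has the same rank and first Chern class as
$N$. It satisfies $\ch_2(N')=0$ and $\chi(N'(-h))=0$. By Riemann--Roch,
$\ch_2(N)=\chi(N(-h))\leq0$. Therefore
\begin{align*}
\ch_2(Q_j)=\ch_2(N)+j(d_j-jr_j)+\tfrac12j^2r_j\leq jd_j-\tfrac12j^2r_j ,
\end{align*}
and we sum over $j$.
\end{proof}

\subsection{The discriminant of a principal bundle}

Let $G$ be the complexification of $K$, with Lie algebra $\fg$ and maximal torus $T$. Since
$G$ is adjoint, the cocharacters of $T$ form the coweight lattice $P^\vee$, and
$\pi_1(G)=P^\vee/Q^\vee$, where $Q^\vee$ is the coroot lattice. Our inner product on coweights
is given by
\begin{align}\label{killing}
\sum_\alpha\alpha(\xi)\alpha(\xi')=2h^\vee\langle\xi,\xi'\rangle ,
\end{align}
where the sum is over all roots. Long roots then have $|\alpha|^2=2$. Since
$\langle\xi,\alpha^\vee\rangle=2\alpha(\xi)/|\alpha|^2$ and $2/|\alpha|^2\in\{1,2,3\}$, we
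have
\begin{align}\label{integral}
\langle P^\vee,Q^\vee\rangle\subset\Z .
\end{align}

By Grothendieck's theorem \cite{Gro}, a holomorphic $G$-bundle on $\PP^1$ is induced from
$\cO(1)$ by a unique dominant coweight $\mu$, its \emph{splitting type}. The root space
$\fg_\alpha$ gives the summand $\cO(\alpha(\mu))$ of the adjoint bundle. The topological type
of the bundle is the class of $\mu$ in $P^\vee/Q^\vee$.

Let $Z\subset\PP^n$ be an analytic set of codimension at least three. Let $\cP$ be a
holomorphic $G$-bundle on $\PP^n\setminus Z$ whose adjoint bundle extends to a reflexive
sheaf $E$. We define
\begin{align*}
\Delta(\cP)=\frac{c_2(E)}{2h^\vee}.
\end{align*}
If $\cP$ is the projectivisation of a sheaf, this is the discriminant of that sheaf.

\begin{thm}\label{bound}
Let $x$ be a general point. Then $\cP$ has the same splitting type $\mu$ on all general lines
through $x$. If $E$ is stable and $\mu\neq0$, then
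\begin{align*}
\Delta(\cP)\ \geq\ \big\lfloor|\mu|^2\big\rfloor+1-\tfrac12|\mu|^2 .
\end{align*}
\end{thm}

\begin{proof}
Apply the construction above to $E$ at a point $x\notin Z$, and remove $b^{-1}(Z)$ from
$Y^\circ$. For a dominant coweight $\mu$, let $\fg^{\geq j}_\mu$ be the sum of the eigenspaces
of $\ad\mu$ with eigenvalue at least $j$. The stabiliser of this flag in $G$ is a parabolic
subgroup $P_\mu$, so its $G$-orbit is compact. The flag determines the value of each simple
root on $\mu$, so different $\mu$ give disjoint orbits.

At every point of a general fibre of $q$, the flag $\cF^{\geq j}$ lies in one of these orbits.
Only finitely many $\mu$ can occur, because the numbers $r_j$ are fixed. The general fibres
are dense in $Y^\circ$, which is connected. Hence a single $\mu$ occurs, and the flag defines
a reduction of $b^*\cP$ to $P_\mu$ over all of $Y^\circ$.

Let $\ell$ be a general line in a general plane $\Pi$ through $x$. Then
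$\ell\subset Y^\circ$. The map $\pi_1(T)\to\pi_1(P_\mu)$ is surjective, so the $P_\mu$-bundle
over $\ell$ is topologically induced by some $\nu\in P^\vee$. Computing degrees on $\ell$ gives
\begin{align*}
d_j=\sum_{\alpha(\mu)=j}\alpha(\nu).
\end{align*}
By \eqref{killing},
\begin{align*}
\sum_jjd_j=2h^\vee\langle\mu,\nu\rangle,\qquad\sum_jj^2r_j=2h^\vee|\mu|^2 .
\end{align*}
As $c_1(E)=0$, we have $\ch_2(E)=-c_2(E)$. Lemma \ref{pencil} now reads
\begin{align}\label{first}
\Delta(\cP)\geq\tfrac12|\mu|^2-\langle\mu,\nu\rangle=\beta-\tfrac12|\mu|^2,
\qquad\text{where }\ \beta=\langle\mu,\mu-\nu\rangle .
\end{align}

The line $\ell$ is homotopic in $\Pi$ to a line through $x$, and $\Pi$ does not meet $Z$. So
the two lines carry topologically isomorphic $G$-bundles, which means that
$\mu-\nu\in Q^\vee$. By \eqref{integral}, $\beta$ is an integer.

Let $j_0$ and $j_1$ be the least and the greatest $j$ with $r_j\neq0$. Since $\mu\neq0$, we
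have $j_0<j_1$. Summation by parts and $\deg E=0$ give
\begin{align*}
\sum_jjd_j=\sum_{j_0<j\leq j_1}\deg E^{\geq j}.
\end{align*}
Every term on the right is negative, because $E$ is stable. Thus $\langle\mu,\nu\rangle<0$,
that is, $\beta>|\mu|^2$. Hence $\beta\geq\lfloor|\mu|^2\rfloor+1$, and \eqref{first}
completes the proof.
\end{proof}

\begin{cor}\label{onlyA}
Suppose that $E$ is stable and $\mu\neq0$. Then $\Delta(\cP)>\frac12$. If $\Delta(\cP)<1$,
then $G=\mathrm{PGL}_r$ for some $r\geq2$, and $\mu$ is the first or the last fundamental
coweight.
\end{cor}

\begin{proof}
If $s\geq1$ then $\lfloor s\rfloor>s/2$. So Theorem \ref{bound} gives $\Delta(\cP)>1$ when
$|\mu|^2\geq1$, and it gives $\Delta(\cP)>\frac12$ when $|\mu|^2<1$. In the second case the
highest root $\theta$ satisfies $\theta(\mu)\leq\sqrt2\,|\mu|<2$, so $\mu$ is minuscule. The
minuscule coweights are listed in Table \ref{tablemin}. The only ones with $|\mu|^2<1$ are
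those of type $A_{r-1}$ with $i=1$ or $i=r-1$.
\end{proof}

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{c|c|c|c|c|c|c}
Type & $A_{r-1}$ & $B_l\ (l\geq2)$ & $C_l\ (l\geq2)$ & $D_l\ (l\geq4)$ & $E_6$ & $E_7$\\
\hline
$|\mu|^2$ & $\frac{i(r-i)}r,\ 0<i<r$ & $1$ & $\frac l2$ & $1,\ \frac l4$ & $\frac43$ & $\frac32$
\end{tabular}
\caption{Lengths of the minuscule coweights. The types $G_2$, $F_4$ and $E_8$ have none.}
\label{tablemin}
\end{table}

\subsection{Sheaves of small discriminant}

It remains to identify the bundles allowed by Corollary \ref{onlyA}.

\begin{prop}\label{typeA}
Let $E$ be a stable reflexive sheaf of rank $r\geq2$ on $\PP^n$ which splits on a general
line as $\cO(1)\oplus\cO^{r-1}$. If $\Delta(E)<1$, then $r\leq n$ and $E\cong\cT_{r+1}$ in
suitable unitary coordinates.
\end{prop}

\begin{proof}
Let $x$ be a general point. The sheaf $E^{\geq1}$ is saturated of rank one in a reflexive
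sheaf, so it is a line bundle $\cO(e)$. Stability gives $e<1/r$, and thus $e\leq0$. By Lemma
\ref{pencil} we have $\ch_2(E)\leq e-\frac12$, so
\begin{align*}
1>\Delta(E)\geq\frac1{2r}+\frac12-e .
\end{align*}
Hence $e=0$, and $E^{\geq1}$ is generated by a section $s_x\in H^0(E)$. On a general line
through $x$, this section takes values in the summand $\cO(1)$, and it has no zero away from
$x$. Therefore $s_x(x)=0$.

Let $r'$ be the generic rank of the evaluation map $H^0(E)\otimes\cO\to E$. We have just seen
that this map has a kernel at a general point, so $h^0(E)>r'\geq1$. Choose a subspace
$W\subset H^0(E)$ of dimension $r'+1$ such that the image $E'$ of $W\otimes\cO\to E$ has rank
$r'$. The kernel is reflexive of rank one, so there is an exact sequence
\begin{align*}
0\longrightarrow\cO(-a)\longrightarrow W\otimes\cO\longrightarrow E'\longrightarrow0 .
\end{align*}
Since $W$ injects into $H^0(E)$, we have $\deg E'=a\geq1$. The slope of $E$ is $1/r$, so
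stability forces $r'=r$ and then $a=1$. Thus $E'\subset E$ have the same rank and degree, and
$E=(E')^{**}$.

The first map in the sequence is given by $r+1$ linear forms. If they were dependent, then
$\cO$ would be a direct summand of $E'$ and of $E$, contradicting stability. So they are
independent, and $r+1\leq n+1$. The cokernel depends only on their span, which is the span of
$z_1,\dots,z_{r+1}$ after a unitary change of coordinates. Hence $E'\cong\cT_{r+1}$. This
sheaf is reflexive, so $E=E'$.
\end{proof}

\section{Singularities of small density}\label{small}

\subsection{Classification of cones}

Let $A$ be a HYM cone. The Bianchi identity and $\iota_{\partial_r}F_A=0$ show that $|F_A|$
is homogeneous of degree $-2$. A point near which $|F_A|$ is bounded has density zero, so $S$
is exactly the set near which $|F_A|$ is unbounded. Hence $S$ is invariant under dilations.
Being analytic, it is a complex cone. We put
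\begin{align*}
U=\C^m\setminus(S\cup\{0\}),\qquad U/\C^*=\PP^n\setminus Z .
\end{align*}
The sets removed have real codimension at least six, so $U$ is $2$-connected. In particular
the holonomy group $H\subset K$ of $A$ over $U$ is connected.

\begin{lemma}\label{reduce}
The Lie algebra of $H$ is a sum of simple ideals $\fh_a$. Let $A_a$ be the induced connection
for the adjoint group of $\fh_a$, and let $j_a$ be the Dynkin index of $\fh_a\subset\fk$. Then
\begin{align*}
\Theta(A)=\sum_aj_a\,\Theta(A_a).
\end{align*}
Each $A_a$ is the pullback of an admissible HYM connection with full holonomy on
$\PP^n\setminus Z$. If $\cP_a$ is the associated holomorphic bundle, then its adjoint sheaf is
stable and $\Theta(A_a)=\Delta(\cP_a)$.
\end{lemma}

\begin{proof}
The Lie algebra of $H$ is reductive. The component of $F_A$ in its centre consists of closed
primitive $(1,1)$-forms, which are therefore also coclosed. Their coefficients are harmonic
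on $U$ and locally square integrable on $\C^m$. They extend harmonically across $S\cup\{0\}$,
because a cut-off function at distance $\epsilon$ from an analytic set of real codimension at
least six has Hessian of local $L^2$-norm $O(\epsilon)$. These coefficients are homogeneous
of degree $-2$, so they vanish. By the Ambrose--Singer theorem the centre is zero. The ideals
$\fh_a$ are orthogonal in $\fk$, which gives the formula for $\Theta(A)$.

Since $F_A$ has type $(1,1)$, we also have $\iota_{J\partial_r}F_A=0$. The horizontal lifts
of $r\partial_r$ and $Jr\partial_r$ therefore generate an action of $\C$ on the holonomy
bundle which preserves the connection. The element $2\pi i$ acts as a parallel gauge
transformation, and hence by a central element of $H$. It acts trivially on the bundle of
$A_a$. Thus $A_a$ descends to $\PP^n\setminus Z$, with the same holonomy.

Write the K\"ahler form of $\C^m$ as $r\,dr\wedge\eta+r^2\omega_1$. Here $\eta$ is the contact
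form of the sphere, and $\omega_1$ is the Fubini--Study form for which a line has area $\pi$.
The descended connection is HYM for $\omega_1$. Integrating \eqref{calib} over the unit ball
gives
\begin{align*}
\frac1{8\pi^2}\int_{B_1}|F_{A_a}|^2
&=\frac{2\pi}{2m-4}\int_{\PP^n}\gamma(A_a)\wedge\frac{\omega_1^{n-2}}{(n-2)!}
=\alpha_{2m-4}\int_{\PP^n}\gamma(A_a)\wedge\Big(\frac{\omega_1}\pi\Big)^{n-2}.
\end{align*}
In particular the descended connection has finite energy. The complexified adjoint
representation of $\fh_a$ is irreducible, so the adjoint sheaf is stable by Theorem
\ref{bandosiu}.

The form $(\omega_1/\pi)^{n-2}$ is the average of the currents of integration over all planes
$\Pi\subset\PP^n$. Almost every plane misses $Z$, and for such a plane
$\int_\Pi\gamma(A_a)=\Delta(\cP_a)$. Since $\gamma(A_a)$ is integrable, Fubini's theorem gives
$\Theta(A_a)=\Delta(\cP_a)$.
\end{proof}

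In particular $\Theta(\FS_k)=\Delta(\cT_k)=\Theta_k$. We can now prove the main result.

\begin{thm}\label{cones}
A HYM cone $A$ on $\C^m$ with structure group $K$ satisfies $0<\Theta(A)<1$ if and only if, up
to a unitary change of coordinates and a gauge transformation, it is induced from $\FS_k$ by a
homomorphism $\SU(k-1)\to K$ of Dynkin index one, for some $3\leq k\leq m$. In that case
\begin{align*}
\Theta(A)=\frac k{2(k-1)} .
\end{align*}
\end{thm}

\begin{proof}
The induced cones have the stated density. Conversely, suppose that $0<\Theta(A)<1$. By Lemma
\ref{reduce} we have $0<\Delta(\cP_a)<1$ for every $a$.

Suppose that the splitting type of $\cP_a$ in Theorem \ref{bound} were zero. Then on a general
plane $\cP_a$ would lift to the simply connected group, because the obstruction lies in
$H^2(\PP^2;\pi_1)$ and is detected on a line. This would make $\Delta(\cP_a)$ an integer, which
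is impossible. So Corollary \ref{onlyA} applies, and $\Delta(\cP_a)>\frac12$ for every $a$. It
follows that there is only one simple factor, that its Dynkin index is one, and that it is
$\mathfrak{su}(r)$ for some $r\geq2$.

Since $Z$ has real codimension at least six, restriction from $\PP^n$ to $\PP^n\setminus Z$ is
an isomorphism on $H^2$ and $H^3$ with integer coefficients. So the $\PU(r)$-bundle on
$\PP^n\setminus Z$ lifts to a Hermitian vector bundle, whose determinant is topologically some
$\cO(d)$. Give the determinant its Fubini--Study connection. Together with the
$\PU(r)$-connection, this defines an irreducible admissible unitary HYM connection. By Theorem
\ref{bandosiu} it comes from a stable reflexive sheaf $E$, and $\Delta(E)=\Theta(A)<1$.

By Corollary \ref{onlyA}, after twisting and possibly dualising we may assume that $E$ splits
on a general line as $\cO(1)\oplus\cO^{r-1}$. Dualising only changes the identification of the
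holonomy algebra with $\mathfrak{su}(r)$. Proposition \ref{typeA} gives $E\cong\cT_k$ with
$k=r+1\leq m$.

The cone $\FS_k$ also defines an admissible HYM connection on $\cT_k$. By the uniqueness in
Theorem \ref{bandosiu}, the two $\PU(r)$-connections are isomorphic. As $U$ is $2$-connected,
the holonomy bundle of $A$ lifts to the universal cover $\SU(r)$ of $H$, and a $\PU(r)$-bundle
on $U$ has only one such lift. Hence the lift is $\FS_k$, and $A$ is induced from it by
$\SU(r)\to H\subset K$.
\end{proof}

\subsection{The optimal regularity constant}

Let $a(K)$ be the largest rank of a subsystem of type $A$ in the system of long roots of $K$.
A homomorphism $\SU(s+1)\to K$ of index one exists if and only if $s\leq a(K)$. Indeed, such a
homomorphism preserves inner products and sends the simple coroots to vectors of squared
length two in $Q^\vee$. These vectors are the coroots of the long roots, so we obtain a
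subsystem of type $A_s$. Conversely, such a subsystem generates a subalgebra
$\mathfrak{su}(s+1)$ of index one. We put
\begin{align}\label{eps}
k(m,K)=\min\{m,\,a(K)+2\},\qquad\varepsilon(m,K)=\Theta_{k(m,K)} .
\end{align}
The numbers $\Theta_k$ decrease with $k$. So by Theorem \ref{cones}, $\varepsilon(m,K)$ is the
least density of a non-flat HYM cone on $\C^m$ with structure group $K$.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{c|c|c|c|c|c|c|c|c|c}
$\fk$ & $\mathfrak{su}(r)$ & $\mathfrak{sp}(l)$ & $\mathfrak{so}(7)$ &
$\mathfrak{so}(2l),\ \mathfrak{so}(2l+1)$, $l\geq4$ & $\fg_2$ & $\mathfrak f_4$ &
$\mathfrak e_6$ & $\mathfrak e_7$ & $\mathfrak e_8$\\
\hline
$a(K)$ & $r-1$ & $1$ & $3$ & $l-1$ & $2$ & $3$ & $5$ & $7$ & $8$\\
$\varepsilon(m,K)$ & $\frac{r+1}{2r}$ & $\frac34$ & $\frac58$ & $\frac{l+1}{2l}$ & $\frac23$ &
$\frac58$ & $\frac7{12}$ & $\frac9{16}$ & $\frac59$
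\end{tabular}
\caption{The optimal constant for $m\geq a(K)+2$. For smaller $m$ it is $\frac m{2(m-1)}$.}
\label{tableeps}
\end{table}

\begin{thm}\label{points}
Let $A$ be an admissible HYM connection on a K\"ahler manifold, and let $x$ be a point of its
singular set $S$. Let $l$ be the complex codimension of $S$ at $x$. Then
\begin{align*}
\Theta(A;x)\geq\max\Big\{\varepsilon(m,K),\ \frac l{2(l-1)}\Big\}.
\end{align*}
If $\Theta(A;x)<1$, then there is no bubbling in the blow-up at $x$, and the tangent cone is
induced from $\FS_k$ for some $3\leq k\leq\min\{l,k(m,K)\}$.
\end{thm}

\begin{proof}
We may assume that $\Theta(A;x)<1$. By Theorem \ref{tangent} there is no bubbling, and the
tangent cone has density $\Theta(A;x)>0$. By Theorem \ref{cones} it is induced from $\FS_k$
with $k\leq k(m,K)$. In particular every singular point has density greater than $\frac12$.

Let $y$ be a point of the tangent cone of the analytic set $S$ at $x$. Then $y$ is a limit of
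singular points of the rescaled connections. By monotonicity, the limiting energy measure has
density at least $\frac12$ at $y$. So $y$ lies in the singular set of $\FS_k$, which has
codimension $k$. The tangent cone of $S$ has codimension $l$. Hence $k\leq l$, and
$\Theta(A;x)=\Theta_k\geq\Theta_l$.
\end{proof}

The cones $\FS_k$ show that both bounds are attained. Blowing down instead of up gives a
Liouville theorem.

\begin{thm}\label{liouville}
Let $A$ be a smooth non-flat HYM connection on $\C^m$. Then either $\Theta(A;\infty)\geq1$ or
$\Theta(A;\infty)=\Theta_k$ for some $3\leq k\leq k(m,K)$. In particular
\begin{align*}
\Theta(A;\infty)\geq\varepsilon(m,K)\geq\frac m{2(m-1)} .
\end{align*}
\end{thm}

\begin{proof}
By monotonicity $\Theta(A;\infty)>0$. If it is less than $1$, then by Theorem \ref{tangent} it
is the density of a HYM cone, and Theorem \ref{cones} applies.
\end{proof}

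\begin{thm}\label{epsreg}
For every $\delta>0$ there are constants $\rho,C>0$, depending only on $m$, $K$ and $\delta$,
with the following property. If $A$ is an admissible HYM connection on the unit ball of $\C^m$
and
\begin{align*}
\frac1{8\pi^2\alpha_{2m-4}}\int_{B_1}|F_A|^2\leq\varepsilon(m,K)-\delta ,
\end{align*}
then $A$ is smooth on $B_\rho$ and $|F_A|\leq C$ there. For every $m$ and $K$, the statement is
false when $\delta=0$.
\end{thm}

\begin{proof}
Write $\varepsilon=\varepsilon(m,K)$. Choose $\rho<\frac12$ so small that
$(1-2\rho)^{4-2m}(\varepsilon-\delta)\leq\varepsilon-\delta/2$. By monotonicity,
\begin{align}\label{uniform}
\Theta(A;y,r)\leq\varepsilon-\delta/2\qquad\text{for all }|y|\leq2\rho\text{ and }r\leq1-2\rho .
\end{align}
By Theorem \ref{points}, $A$ is smooth near the closed ball of radius $2\rho$.

Suppose that there is no uniform bound for the curvature on $B_\rho$. Then there are
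connections $A_i$ as in the statement for which the maximum of $(2\rho-|y|)^2|F_{A_i}(y)|$
over $|y|\leq2\rho$ tends to infinity. Let $y_i$ be a maximum point, and rescale about $y_i$ so
that the curvature there has norm $1$. The rescaled curvatures are bounded by $4$ on balls
whose radii tend to infinity. By Uhlenbeck's compactness theorem \cite{Uhl} and elliptic
regularity, a subsequence converges smoothly, up to gauge, to a non-flat HYM connection on
$\C^m$. By \eqref{uniform} its density at infinity is at most $\varepsilon-\delta/2$. This
contradicts Theorem \ref{liouville}.

The cone induced from $\FS_{k(m,K)}$ is singular at the origin and has density $\varepsilon$.
This proves the last assertion.
\end{proof}

\subsection{Smooth connections of least growth}\label{entire}

We now check that the bound $m/(2m-2)$ in Theorem \ref{liouville} is attained by a smooth
$\SU(m)$-connection. This connection was found by Correia \cite{Cor} and Harland--N\"olle
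\cite{HN}. We include a derivation in holomorphic gauge to keep the discussion complete.

Put $s=|z|^2$ and $t=\log s$. For a function $u(t)$, consider the Hermitian metric
\begin{align*}
\mathsf H=e^{-u/m}\Big(I+(e^u-1)\frac{zz^*}s\Big)
\end{align*}
on the trivial holomorphic bundle of rank $m$. It has determinant one and is
$\mathrm U(m)$-invariant. Let $L$ be the holomorphic line subbundle over $\C^m\setminus\{0\}$
spanned by $z$. By invariance, the mean curvature $\sum_jF_{j\bar j}$ is scalar on $L$ and on
$L^\perp$. It is trace free, so it vanishes if its $L$-component does.

The section $z$ has squared norm $e^\phi$, where $\phi=t+\frac{m-1}mu$. So $L$ has mean
curvature $-(\phi''+(m-1)\phi')/s$. The splitting $L\oplus L^\perp$ does not depend on $u$, and
hence neither does the off-diagonal part $\sigma\in\Omega^{0,1}(\mathrm{Hom}(L^\perp,L))$ of
$\bar\partial$. Its squared norm is $(m-1)/s$ for the flat metric, and therefore $(m-1)e^u/s$
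for $\mathsf H$. By the Gauss equation, the HYM condition becomes
\begin{align}\label{ode}
u''+(m-1)u'=m(e^u-1).
\end{align}

In the variable $s$, this equation has a regular singular point at $0$ with exponents $1$ and
$-m$. It therefore has a convergent power series solution $u=-s+O(s^2)$, for which
$\mathsf H$ is smooth at the origin. This solution satisfies
\begin{align*}
u'(t)=m\int_{-\infty}^te^{(m-1)(\tau-t)}\big(e^{u(\tau)}-1\big)\,d\tau .
\end{align*}
As long as $u<0$ we have $-\frac m{m-1}<u'<0$, so $u$ is decreasing and exists for all $t$. The
same formula shows that $u'$ has a negative limit. Hence, as $t\to\infty$,
\begin{align*}
u\to-\infty,\qquad u'\to-\frac m{m-1},\qquad u''\to0 .
\end{align*}

Thus $\phi'$ and $\phi''$ tend to zero, and the curvature of $L$ is $o(1/s)$. The terms of the
curvature which involve $\sigma$ are $O(e^{u/2}/s)$. The metric on the quotient by $L$ is
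conformal to the standard one, so the trace-free part of its curvature is that of $\FS_m$. Its
trace is $o(1/s)$, because $\det\mathsf H=1$. Therefore $|F|=|F_{\FS_m}|+o(1/s)$, and the
density at infinity is $\Theta_m$.

Pulling back the solution on $\C^k$ to $\C^m$ shows that every value $\Theta_k$ with
$3\leq k\leq m$ occurs in Theorem \ref{liouville} for $K=\PU(m)$. Blowing down shows that
$\FS_k$, viewed as an $\SU(k)$-connection, is a limit of smooth HYM connections.

\subsection{Instantons in dimensions seven and eight}

Let $M$ be a manifold of dimension $d=7$ or $8$ with a torsion-free $\Gtwo$- or
$\Spin(7)$-structure. An instanton on $M$ is a connection whose curvature lies in
$\fg_2\otimes\ad P$ or $\mathfrak{spin}(7)\otimes\ad P$ respectively. Let $A_i$ be a sequence
of smooth instantons with structure group $K$ and locally bounded energy. We use the following
results of Tian \cite[Chapters 3 and 4]{Tian}.

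After passing to a subsequence, the measures $|F_{A_i}|^2\vol/8\pi^2$ converge to a measure
$\mathfrak m$. Its density $\Theta(x)=\lim_{r\to0}\mathfrak m(B_r(x))/\alpha_{d-4}r^{d-4}$
exists. The set $S=\{\Theta>0\}$ is closed and has locally finite $\cH^{d-4}$-measure, and
$\Theta$ has a positive lower bound on it. Outside $S$ the connections converge, up to gauge,
to an instanton $A$. At almost every point for the defect measure
$\mathfrak m-|F_A|^2\vol/8\pi^2$, a non-flat anti-self-dual connection on $\R^4$ bubbles off.
At such a point $\Theta\geq1$.

Tangent cones are again limits of this kind, on $\R^d$. The density of a cone is largest at
the origin. The points of maximal density form a linear subspace, called the \emph{spine}.
The measure is invariant under translations along the spine, and $\iota_vF=0$ when $v$ is
radial or lies in the spine.

\begin{thm}\label{exceptional}
Let $S'=\{x\in S:\Theta(x)<\frac34\}$.
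\begin{enumerate}
\item[\textup{(i)}] If $d=7$, every point of $S'$ is an isolated point of $S$.
\item[\textup{(ii)}] If $d=8$, the set $S'$ has Hausdorff dimension at most one.
\end{enumerate}
In both statements the constant $\frac34$ is optimal.
\end{thm}

\begin{proof}
We claim that a tangent cone with density in $(0,\frac34)$ has a spine of dimension less than
$d-6$. Such a cone has no defect measure, since its density is everywhere less than $1$.
Suppose that its spine contains a subspace $V$ of dimension $d-6$. Then the connection is
pulled back from $V^\perp\cong\R^6$. The groups $\Gtwo$ and $\Spin(7)$ act transitively on such
subspaces, and in both cases the subgroup fixing $V$ pointwise is $\SU(3)$. So the curvature
lies in $\mathfrak{su}(3)\otimes\ad P$, and we obtain a HYM cone on $\C^3$. Taking a product
with $V$ does not change the density. Thus this cone has density in $(0,\frac34)$, which
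contradicts Theorem \ref{cones}.

For (i), suppose that $x\in S'$ is a limit of points $x_i\in S\setminus\{x\}$. Rescaling at $x$
by the distances to $x_i$ gives a tangent cone with positive density at some point $y\neq0$.
That density is at most $\Theta(x)$. A tangent cone at $y$ contains the line $\R y$ in its
spine, contradicting the claim.

For (ii), the claim shows that no tangent cone at a point of $S'$ has a spine of dimension two
or more. By the stratification theorem \cite{Whi}, such points form a set of Hausdorff
dimension at most one.

Finally, take the smooth connection of \S\ref{entire} on $\C^3$, pull it back to
$\C^3\times\R^{d-6}$ and blow it down. The limit has density $\frac34$ along the whole of
$\{0\}\times\R^{d-6}$.
\end{proof}

\begin{rem}
Isolated singularities of smaller density do exist. The cones over the canonical connections
on $S^6=\Gtwo/\SU(3)$ and $S^7=\Spin(7)/\Gtwo$ are instantons \cite{HN}. The curvature operators
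of these connections are multiples of the projections onto $\mathfrak{su}(3)$ and $\fg_2$.
Their Ricci tensors are $4g$ and $\frac{16}3g$; for the latter see \cite{Sin}. Taking traces
shows that the multiples are $\frac32$ and $\frac43$, so $|F|^2=18$ and $|F|^2=\frac{224}9$
respectively. The two cones therefore have densities $\frac35$ and $\frac{14}{27}$.
\end{rem}

The method of \S\ref{projective} does not apply to these cones, since they do not descend to a
projective variety. We do not know whether $\frac35$ and $\frac{14}{27}$ are the least densities
of $\Gtwo$- and $\Spin(7)$-instanton singularities.

\begin{thebibliography}{JSW}

\bibitem[AHS]{AHS} M.~F. Atiyah, N.~J. Hitchin and I.~M. Singer, \emph{Self-duality in
four-dimensional Riemannian geometry}, Proc. Roy. Soc. London Ser. A \textbf{362} (1978).

\bibitem[BS]{BS} S. Bando and Y.-T. Siu, \emph{Stable sheaves and Einstein--Hermitian metrics},
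in Geometry and Analysis on Complex Manifolds, World Scientific, 1994.

\bibitem[BR]{BR} C. Bertone and M. Roggero, \emph{Splitting type, global sections and Chern
classes for torsion free sheaves on $\PP^N$}, arXiv:0804.2985.

\bibitem[CS1]{CS1} X. Chen and S. Sun, \emph{Singularities of Hermitian--Yang--Mills connections
and Harder--Narasimhan--Seshadri filtrations}, Duke Math. J. \textbf{169} (2020),
arXiv:1707.08314.

\bibitem[CS2]{CS2} X. Chen and S. Sun, \emph{Reflexive sheaves, Hermitian--Yang--Mills
connections, and tangent cones}, Invent. Math. \textbf{225} (2021), arXiv:1912.09561.

\bibitem[Cor]{Cor} F.~P. Correia, \emph{Hermitian Yang--Mills instantons on Calabi--Yau cones},
arXiv:0910.1096.

\bibitem[DLP]{DLP} J.-M. Dr\'ezet and J. Le Potier, \emph{Fibr\'es stables et fibr\'es
exceptionnels sur $\PP_2$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{18} (1985).

\bibitem[Dyn]{Dyn} E.~B. Dynkin, \emph{Semisimple subalgebras of semisimple Lie algebras},
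Mat. Sbornik \textbf{30} (1952).

\bibitem[EF]{EF} G. Elencwajg and O. Forster, \emph{Bounding cohomology groups of vector bundles
on $\PP_n$}, Math. Ann. \textbf{246} (1980).

\bibitem[Gro]{Gro} A. Grothendieck, \emph{Sur la classification des fibr\'es holomorphes sur la
sph\`ere de Riemann}, Amer. J. Math. \textbf{79} (1957).

\bibitem[GW]{GW} D. Gutwein and Y. Wang, \emph{The moduli space of conically singular instantons
over an $\SU(3)$-manifold}, arXiv:2604.06057.

\bibitem[HN]{HN} D. Harland and C. N\"olle, \emph{Instantons and Killing spinors}, J. High Energy
Phys. (2012), arXiv:1109.3552.

\bibitem[IW]{IW} T. Ilmanen and B. White, \emph{Sharp lower bounds on density for
area-minimizing cones}, Camb. J. Math. \textbf{3} (2015).

\bibitem[JSW]{JSW} A. Jacob, H. S\'a Earp and T. Walpuski, \emph{Tangent cones of Hermitian
Yang--Mills connections with isolated singularities}, arXiv:1610.08283.

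\bibitem[Lan]{Lan} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of
Math. \textbf{159} (2004).

\bibitem[Nak]{Nak} H. Nakajima, \emph{Compactness of the moduli space of Yang--Mills connections
in higher dimensions}, J. Math. Soc. Japan \textbf{40} (1988).

\bibitem[Pri]{Pri} P. Price, \emph{A monotonicity formula for Yang--Mills fields}, Manuscripta
Math. \textbf{43} (1983).

\bibitem[SW]{SW} B. Sibley and R. Wentworth, \emph{Analytic cycles, Bott--Chern forms, and
singular sets for the Yang--Mills flow on K\"ahler manifolds}, Adv. Math. \textbf{279} (2015).

\bibitem[Sin]{Sin} R. Singhal, \emph{Deformations of $\Gtwo$-instantons on nearly $\Gtwo$
manifolds}, arXiv preprint, 2021.

\bibitem[SS]{SS} C. Spotti and S. Sun, \emph{Explicit Gromov--Hausdorff compactifications of
moduli spaces of K\"ahler--Einstein Fano manifolds}, Pure Appl. Math. Q. \textbf{13} (2017).

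\bibitem[TT]{TT} T. Tao and G. Tian, \emph{A singularity removal theorem for Yang--Mills fields
in higher dimensions}, J. Amer. Math. Soc. \textbf{17} (2004).

\bibitem[Tia]{Tian} G. Tian, \emph{Gauge theory and calibrated geometry, I}, Ann. of Math.
\textbf{151} (2000).

\bibitem[Uhl]{Uhl} K. Uhlenbeck, \emph{Removable singularities in Yang--Mills fields} and
\emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. \textbf{83} (1982).

\bibitem[Wan]{Wang} Y. Wang, \emph{Atiyah classes and the essential obstructions in deforming a
singular $\Gtwo$-instanton}, arXiv preprint.

\bibitem[Whi]{Whi} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and
harmonic maps}, J. Reine Angew. Math. \textbf{488} (1997).

\end{thebibliography}

\end{document}
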